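\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\renewcommand{\H}{\mathcal H}
\newcommand{\Hl}{\{H_\lambda\}_{\lambda\in\Lambda}}
\newcommand{\h}{\hookrightarrow_h}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\d}{{\rm d}}
\newcommand{\hd}{\widehat{\d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Finitely presented common quotients]{Finitely presented common quotients of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the families of groups that have a common finitely presented acylindrically hyperbolic quotient. Such a quotient exists for every sequence of acylindrically hyperbolic groups with computable presentations and computable geometric constants, while computability of the presentations alone is not enough. The main tool is a version of Higman's embedding theorem that preserves hyperbolic Cayley graphs. As an application, we obtain a finitely presented acylindrically hyperbolic group which is a quotient of every non-elementary hyperbolic group. It has property $FL^p$ for all $p\in[1,+\infty)$ and is of non-uniform exponential growth.
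\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{acylindrically hyperbolic} if it has a non-elementary isometric action on a hyperbolic space with the following property: for each $\e>0$ there are $R,N$ such that, whenever two points are at distance at least $R$, at most $N$ group elements move both of them by at most $\e$. This class was singled out by Osin \cite{Osi16}. It contains the non-elementary hyperbolic groups, and its members have an abundance of quotients.

Hull \cite[Corollary 1.6]{Hull} constructed a common acylindrically hyperbolic quotient for any two finitely generated groups from this class. Minasyan and Osin \cite[Theorem 1.1]{MO} did the same for countably many countable groups at once, and their quotient is finitely generated. It is defined by infinitely many relators, since every group of the family requires its own. Our goal is to decide when finitely many relators suffice.

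The answer involves computability. We call a sequence of groups \emph{effective} if one algorithm enumerates their presentations and computes, for each of them, a \emph{certificate} of acylindrical hyperbolicity. A certificate consists of two elements and one integer, which bounds the constants in the definition of a hyperbolically embedded subgroup; see Definition \ref{cert}.

\begin{thm}\label{main}
For every family of groups $\mathcal F$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\mathcal F$ has a common finitely presented acylindrically hyperbolic quotient.
\item[(b)] $\mathcal F$ has a common finitely generated, recursively presented, acylindrically hyperbolic quotient.
\item[(c)] There is an effective sequence such that each group in $\mathcal F$ surjects onto one of its terms.
\end{enumerate}
The quotient in {\rm (a)} can be chosen to be $2$-generated and to contain a copy of every finitely presented group.
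\end{thm}

Every countable acylindrically hyperbolic group has a quotient with a certificate. So (c) is the hypothesis of Minasyan and Osin with the data required to be computable. If nothing is assumed to be computable, our method still strengthens their conclusion.

\begin{thm}\label{relative}
Every countable family of countable acylindrically hyperbolic groups has a common $2$-generated quotient $Q$ with the following property. There are a non-elementary acylindrical action of $Q$ on a hyperbolic space and three finitely generated subgroups with bounded orbits such that $Q$ is the quotient of their free product by finitely many relators.
\end{thm}

One would like to dispense with certificates and ask only that the presentations be computable. This is impossible, even for finite presentations.

\begin{thm}\label{sharp}
There is a computable sequence of finite presentations of acylindrically hyperbolic groups which have no non-trivial recursively presented common quotient.
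\end{thm}

The implication (b)$\Rightarrow$(a) rests on a refinement of Higman's embedding theorem \cite{Hig}. Known refinements make the embedded group undistorted \cite{Ols}, or malnormal with the congruence extension property \cite{Wag}. Ours concerns extension of actions on hyperbolic spaces, a problem studied in general by Abbott, Hume and Osin \cite{AHO}.

\begin{thm}\label{embed}
Every finitely generated recursively presented group $G$ embeds in a finitely presented group $P$ with the following property. For each generating set $Y$ of $G$ whose Cayley graph is hyperbolic, there is a generating set $Z$ of $P$ such that the Cayley graph of $P$ with respect to $Z$ is hyperbolic, the inclusion $(G,\d_Y)\to(P,\d_Z)$ is a quasi-isometric embedding, and $\Hl\h(G,Y)$ implies $\Hl\h(P,Z)$.
\end{thm}

Here $Y$ may be infinite and need not be computable, and $P$ does not depend on $Y$.

We turn to applications. Finitely generated infinite groups that fix a point in every action on a finite dimensional contractible space first appeared in \cite{Aetal}, and acylindrically hyperbolic ones in \cite{MO}. Finitely presented groups with related fixed point properties are given in \cite{Aetal,CK}. We show that all the properties obtained in \cite{MO} are compatible with finite presentability. Recall that $FL^p$ is the fixed point property for affine isometric actions on $L^p$-spaces.

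\begin{cor}\label{cor1}
There is a finitely presented acylindrically hyperbolic group $Q$ which is a quotient of every non-elementary hyperbolic group. Moreover:
\begin{enumerate}
\item[(a)] $Q$ has $FL^p$ for all $p\in[1,+\infty)$, and hence Kazhdan's property $(T)$;
\item[(b)] $Q$ fixes a point whenever it acts on a contractible Hausdorff space of finite covering dimension;
\item[(c)] $Q$ acts only trivially on finite dimensional, locally finite, contractible simplicial complexes;
\item[(d)] $Q$ is not uniformly non-amenable;
\item[(e)] for all large $n$ and all $r$, there is a finite generating set of $Q$ whose ball of radius $r$ consists of elements of order at most $n$.
\end{enumerate}
\end{cor}

A group of exponential growth has \emph{non-uniform exponential growth} if the infimum of its growth rates over finite generating sets is $1$. Sauer and Schesler \cite{SS} recently proved that Thompson's group $V$, which is finitely presented, is such a group. Applying the theorem of Minasyan and Osin to the groups $Aut(F_n)$, they also found a finitely generated acylindrically hyperbolic example with property $(T)$. We combine the features of these two examples.

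\begin{cor}\label{cor2}
The group $Q$ in Corollary \ref{cor1} can be chosen to have non-uniform exponential growth. Thus there is a finitely presented acylindrically hyperbolic Kazhdan group of non-uniform exponential growth.
\end{cor}

We have not computed certificates for the groups $Aut(F_n)$, so our proof uses finite extensions of right-angled Coxeter groups in their place.

Section 2 recalls the results we quote and defines certificates. In Section 3 we extend hyperbolic Cayley graphs to amalgams over bounded subgroups. Section 4 contains the main construction and the proof of Theorem \ref{embed}. Two effective sequences are produced in Section 5, and the remaining statements are proved in Section 6.

\section{Preliminaries}

Generating sets $Y$ used for Cayley graphs are symmetric and contain $1$. We write $\Gamma(G,Y)$, $\d_Y$ and $|\cdot|_Y$ for the Cayley graph, word metric and word length. A subset is \emph{$Y$-bounded} if $|\cdot|_Y$ is bounded on it. As in \cite{MO}, $\delta$-hyperbolicity refers to the inequality
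\begin{equation}\label{four}
\d(x,z)+\d(y,w)\le\max\{\d(x,y)+\d(z,w),\ \d(x,w)+\d(z,y)\}+\delta .
\end{equation}

Let $\Hl$ be a collection of subgroups of $G$ and let $\H=\bigsqcup_\lambda H_\lambda$. The graph $\Gamma(G,Y\sqcup\H)$ contains the complete graph $\Gamma(H_\lambda,H_\lambda)$, whose vertices are the elements of $H_\lambda$ and whose edges are labelled by letters of $H_\lambda$. For $h\in H_\lambda$, let $\hd(1,h)\in[0,\infty]$ be the infimum of the lengths of paths from $1$ to $h$ that use no edge of $\Gamma(H_\lambda,H_\lambda)$. Following \cite{DGO}, we say that the collection is \emph{hyperbolically embedded}, and write $\Hl\h(G,Y)$, if $\Gamma(G,Y\sqcup\H)$ is hyperbolic and each $H_\lambda$ has finite $\hd$-balls. We allow $\Lambda=\emptyset$, in which case the condition says that $\Gamma(G,Y)$ is hyperbolic.

The condition is unaffected by adding a $Y$-bounded set to $Y$ \cite[Lemma 4.4]{MO}. It implies that $H_\lambda\cap gH_\mu g^{-1}$ is finite unless $\lambda=\mu$ and $g\in H_\lambda$ \cite[Proposition 4.33]{DGO}. A group with a proper infinite hyperbolically embedded subgroup is acylindrically hyperbolic \cite[Theorem 1.2]{Osi16}.

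An acylindrically hyperbolic group $G$ has a largest finite normal subgroup, its \emph{finite radical}. The quotient by this subgroup is acylindrically hyperbolic and has trivial finite radical (see \cite[Section 5]{MO}). Passing to this quotient preserves both finite and recursive presentability.

\begin{lem}[{\cite[Theorem 1.2]{Osi16}, \cite[Corollary 5.7]{Hull}}]\label{three}
Let $G$ be acylindrically hyperbolic with trivial finite radical. Then $G$ has a generating set $Y$ and infinite cyclic subgroups $A,B,K$ such that $\Gamma(G,Y)$ is hyperbolic and $\{A,B,K\}\h(G,Y)$.
\end{lem}

We use the two main tools of Minasyan and Osin. The first is a special case of \cite[Proposition 3.3]{MO}, which builds on \cite{Hull}. The finite sets excluded there are $\hd$-balls of a common radius, as explained at the start of its proof.

\begin{prop}\label{SC}
Suppose that $\{\la a_k\ra,\la b_k\ra\}_{k\in I}\cup\{K\}\h(G,Z)$, where $I\neq\emptyset$ and all these subgroups are infinite cyclic. Then there are $n,r\in\N$ with the following property. Let $\gamma\colon G\to\overline G$ be the quotient by a set of relators of the form
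\begin{equation}\label{W}
z\,a_k^{m_1}b_k^{m_1}\cdots a_k^{m_n}b_k^{m_n}\qquad(z\in Z,\ k\in I),
\end{equation}
where the integers $m_i$ of all the relators are positive and pairwise distinct, and both $\hd(1,a_k^{m_i})$ and $\hd(1,b_k^{m_i})$ are at least $r$. Put $Z'=Z\cup\bigcup_k(\la a_k\ra\cup\la b_k\ra)$. Then $\gamma$ is injective on $Z'\cup K$ and $\gamma(K)\h(\overline G,\gamma(Z'))$.
\end{prop}

Here $\gamma(K)$ is infinite and does not contain $\gamma(a_k)$, so $\overline G$ is acylindrically hyperbolic. The second tool consists of the proof of \cite[Lemma 4.6]{MO} and of \cite[Lemma 4.7]{MO}.

\begin{lem}\label{uniform}
{\rm (a)} There is a constant $D$ with the following property. Let $C\in\N$, let $\Gamma(G,Y)$ be $C$-hyperbolic, and let $A,B$ be $C$-quasiconvex cyclic subgroups. If $Z=\{g: |g|_Y\le C\}$, then $\Gamma(G,Z\sqcup A\sqcup B)$ is $D$-hyperbolic.

{\rm (b)} Suppose that each group $G_k$ has a collection of subgroups hyperbolically embedded with respect to $Z_k$, and that the corresponding graphs are uniformly hyperbolic. Then the union of these collections is hyperbolically embedded in the free product of the $G_k$ with respect to $\bigcup_kZ_k$.
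\end{lem}

A presentation on a finite or countable alphabet is \emph{recursive} if its generators and relators are recursively enumerable. A countable group $A$ embeds in a $2$-generated group $B$ \cite[Theorem IV.3.1]{LS}. The construction is explicit: a recursive presentation of $A$ gives one of $B$, together with computable words for the generators of $A$. By Higman's theorem \cite{Hig}, every finitely generated recursively presented group embeds in a finitely presented group, and some finitely presented group contains all finitely presented groups.

\begin{defn}\label{cert}
A \emph{certificate} for a presentation $G=\la X\mid\mathcal R\ra$ is a triple $(a,b,N)$, where $a,b$ are words in $X^{\pm1}$ and $N\in\N$, for which there exists a generating set $Y\supseteq X$ such that $\Gamma(G,Y)$ is $N$-hyperbolic and
\[
\hd(1,a^m)\ge |m|/N,\qquad \hd(1,b^m)\ge|m|/N\qquad\text{for all } m\in\Z .
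\]
Here $\hd$ is measured in $\Gamma(G,Y\sqcup\la a\ra\sqcup\la b\ra)$. A sequence of groups $G_k$ is \emph{effective} if it has presentations that are recursive uniformly in $k$, with certificates computable from $k$.
\end{defn}

No computability is required of $Y$. The inequalities force $a$ and $b$ to have infinite order. Every countable acylindrically hyperbolic group with trivial finite radical has a presentation with a certificate, and any finite generating set may serve as $X$. This follows from Lemma \ref{three}, because $\hd$ is bounded below by a multiple of the word length with respect to a finite subset of the subgroup \cite[Lemma 4.11]{DGO}.

\section{Amalgamated products over bounded subgroups}

\begin{defn}
Let $G\le P$ have generating sets $Y$ and $Z$. We say that $(P,Z)$ \emph{extends} $(G,Y)$ if $(G,\d_Y)\to(P,\d_Z)$ is a quasi-isometric embedding and every collection hyperbolically embedded in $(G,Y)$, including the empty one, is hyperbolically embedded in $(P,Z)$.
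\end{defn}

This relation is transitive, and bounded sets stay bounded in an extension. Adding a bounded set to $Y$ gives an extension.

We will use the following criterion \cite[Proposition 3.1]{Bow}. Suppose that any two vertices $p,q$ of a graph are joined by a chosen path $\mathcal L(p,q)$. Suppose also that, for some $h$, the path $\mathcal L(p,q)$ has diameter at most $h$ if $\d(p,q)\le1$, and always lies in the $h$-neighbourhood of $\mathcal L(p,o)\cup\mathcal L(o,q)$ for every vertex $o$. Then the graph is hyperbolic.

Let $P=G*_AB$. Every element of $P$ has a \emph{reduced form} $g_0b_1g_1\cdots b_ng_n$, where $n\ge0$, $b_i\in B\setminus A$, $g_i\in G$, and $g_i\notin A$ for $0<i<n$. We call the $g_i$ its \emph{$G$-syllables}. The double cosets $Ag_iA$ depend only on the element.

\begin{lem}\label{amalgam}
Let $P=G*_AB$ and let $Y=AYA$ be a generating set of $G$. Let $Y^*$ be the set of elements of $P$ all of whose $G$-syllables lie in $Y$. Then $(P,Y^*)$ extends $(G,Y)$.
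\end{lem}

\begin{proof}
Note that $A\subseteq Y$ and $Y\cup B\subseteq Y^*$. Fix $\Hl$ and put $\Xi=\Gamma(G,Y\sqcup\H)$ and $\Theta=\Gamma(P,Y^*\sqcup\H)$. Each left coset $U$ of $G$ spans a copy of $\Xi$ in $\Theta$ and is a vertex of the Bass--Serre tree. For $p\in U$ let $\pi_U(p)=\{p\}$. For $p\notin U$ let $\pi_U(p)\subseteq U$ be the coset of $A$ which is the first edge of the segment $[U,pG]$ of the tree. These sets have diameter at most $1$ in the copy of $\Xi$.

Choose $\rho(p)\in\pi_G(p)$ for each $p\in P$. We claim that $p^{-1}q\in Y^*$ implies $g:=\rho(p)^{-1}\rho(q)\in Y$. This is clear if $g\in A$. Otherwise write $p=\rho(p)p'$ and $q=\rho(q)q'$. Each of $p',q'$ is either trivial or has a reduced form starting with an element of $B\setminus A$. So $(p')^{-1}gq'$ is a reduced form of $p^{-1}q$ in which $g$ is a $G$-syllable, and the claim follows. Also, an $\H$-edge outside $G$ has both endpoints in one coset $U\ne G$, so $\rho$ sends them to one coset of $A$.

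Thus $\rho$ turns a path in $\Theta$ between elements of $G$ into a path in $\Xi$ of the same length and with the same endpoints. Every $\H$-edge of the new path is an edge of the old one. Hence the metrics $\hd$ defined by $\Xi$ and $\Theta$ agree. Taking $\Lambda=\emptyset$ shows that $(G,\d_Y)\to(P,\d_{Y^*})$ is isometric.

It remains to prove that $\Theta$ is hyperbolic if $\Xi$ is. Given $p,q$, choose a reduced form $g_0b_1\cdots b_ng_n$ of $p^{-1}q$ and geodesic words $w_i$ in $Y\sqcup\H$ for the $g_i$. Let $\mathcal L(p,q)$ be the path from $p$ labelled by $w_0b_1w_1\cdots b_nw_n$. If $p^{-1}q\in Y^*$, then each $w_i$ has length at most $1$ and each prefix of the reduced form lies in $Y^*$. So all vertices of $\mathcal L(p,q)$ are within distance $1$ of $p$. The same is true if $p$ and $q$ are joined by an $\H$-edge.

The path $\mathcal L(p,q)$ meets exactly those cosets $U$ of $G$ that lie on $[pG,qG]$. Its piece in $U$ is a geodesic of the copy of $\Xi$ from $\pi_U(p)$ to $\pi_U(q)$. If instead $U\notin[pG,qG]$, then $\pi_U(p)=\pi_U(q)$. Now take a third vertex $o$ and a coset $U\in[pG,qG]$. Then $U$ lies on at least one of $[pG,oG]$ and $[oG,qG]$. So the two or three pieces in $U$ of the paths $\mathcal L(p,q)$, $\mathcal L(p,o)$, $\mathcal L(o,q)$ form, together with at most three edges, a geodesic polygon in the copy of $\Xi$. By hyperbolicity of $\Xi$, the first piece lies in a uniform neighbourhood of the others. The criterion applies.
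\end{proof}

\begin{cor}\label{bounded}
Let $Y$ generate $G$, let $A\le G$ be $Y$-bounded, and let $P=G*_AB$. Let $C_1,\dots,C_l$ be $Y$-bounded subgroups of $G$ containing $A$. Then $(G,Y)$ has an extension $(P,Z)$ such that $Z$ contains $B$ and all the subgroups $\la C_j,B\ra$.
\end{cor}

\begin{proof}
Replace $Y$ by the $Y$-bounded set $A(Y\cup C_1\cup\dots\cup C_l)A$ and let $Z=Y^*$. Since $A\le C_j$, each element of $\la C_j,B\ra$ has a reduced form with $G$-syllables in $C_j$.
\end{proof}

\section{Constructing finitely presented overgroups}

The idea is to enlarge $G$ until all but finitely many of its defining relations are confined to three bounded subgroups. Higman's theorem can then be applied to these subgroups without disturbing the geometry.

\begin{prop}\label{key}
Every finitely generated group $G$ embeds in a group $\widehat G$ with finitely generated subgroups $E_1,E_2,E_3$ such that:
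\begin{enumerate}
\item[(a)] the natural map $E_1*E_2*E_3\to\widehat G$ is onto, and its kernel is normally generated by finitely many elements;
\item[(b)] whenever $\Gamma(G,Y)$ is hyperbolic, $(G,Y)$ has an extension $(\widehat G,Z)$ in which $E_1,E_2,E_3$ are bounded;
\item[(c)] if $G$ is recursively presented, then so is $\widehat G$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G=\la X\mid\mathcal R\ra$, where $X$ is finite and $\mathcal R$ consists of non-empty words. We construct groups $G\le G_1\le G_2\le\widehat G$ from this presentation alone. Along the way we follow an arbitrary generating set $Y$ with $\Gamma(G,Y)$ hyperbolic. We may assume that $X\subseteq Y$.

\smallskip
\emph{Step 1: short relators.} For each $r=x_1\cdots x_n\in\mathcal R$, tile a copy of the square $[0,n]^2$ by unit squares. Label its top side by $r$ from left to right, its other boundary edges by the empty word, and each interior edge by a new letter. Let $T$ consist of $X$ and all the new letters, let $\mathcal S$ consist of the boundary labels of all the unit squares, and put $G_1=\la T\mid\mathcal S\ra$.

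For a vertex $p=(i,j)$ of the tiling, let $v_p\in G_1$ be the label of any path from $(0,0)$ to $p$. Then $v_{(i,n)}=x_1\cdots x_i$, and $v_p=1$ at the other boundary vertices. The label of an edge from $p$ to $q$ equals $v_p^{-1}v_q$. These formulas define mutually inverse homomorphisms between $G_1$ and the free product of $G$ with the free group on the $v_p$, where $p$ runs over the interior vertices of all the tilings. We identify these two groups.

Next we make $T$ bounded. For each $r$ and $i$, choose a geodesic in $\Gamma(G,Y)$ from $1$ to $x_1\cdots x_i$. Its length is at most $n$. Let $g_{(i,j)}$ be its vertex at distance $j$ from $1$, or its endpoint if $j$ exceeds its length. Then $g_p=v_p$ at all boundary vertices. Geodesics issuing from $1$ and ending at distance at most $1$ from each other fellow travel. Hence $\d_Y(g_p,g_q)\le C$ for adjacent $p,q$, where $C$ depends only on the hyperbolicity constant.

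Put $f_p=g_p^{-1}v_p$, which is trivial at boundary vertices. The elements $f_p$ for interior $p$ freely generate a subgroup $F'$, and $G_1=G*F'$. By Lemma \ref{amalgam}, $(G,Y)$ has an extension $(G_1,Y_1)$ with $Y\cup F'\subseteq Y_1$. Since
\[
v_p^{-1}v_q=f_p^{-1}\,(g_p^{-1}g_q)\,f_q ,
\]
the set $T$ is $Y_1$-bounded. Note that $F'$ depends on $Y$, whereas the presentation $\la T\mid\mathcal S\ra$ does not.

Add to $T$ a letter $\bar t$ for each $t\in T$, and add the relators $t\bar t$. We may then assume that all relators are positive words of length between $1$ and $4$, and that every letter occurs in a relator. Enlarging $Y_1$ by a bounded set, we also assume that it contains all products of at most $8$ letters of $T$.

\smallskip
\emph{Step 2: confining the relators.} This step is an algebraic form of barycentric subdivision. Let $\Omega$ be the set of pairs $\omega=(r,i)$, where $r=t_1\cdots t_l\in\mathcal S$ and $1\le i\le l$. Write $t(\omega)=t_i$ and $\omega^+=(r,i+1)$, with $i+1$ read modulo $l$. Write $\omega\sim\omega'$ if $t(\omega)=t(\omega')$. Let $F$ be the free group with basis $\Phi=\{u_\omega,w_\omega:\omega\in\Omega\}$ and put $G_2=G_1*F$. Define $x_\omega=u_\omega^{-1}t(\omega)w_\omega$ and
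\begin{equation}\label{R1}
y_\omega=w_\omega^{-1}u_{\omega^+},\qquad z_{\omega\omega'}=u_\omega^{-1}u_{\omega'},\qquad z'_{\omega\omega'}=w_\omega^{-1}w_{\omega'}\qquad(\omega\sim\omega').
\end{equation}
These elements satisfy
\begin{align}
x_\omega z'_{\omega\omega'}&=z_{\omega\omega'}x_{\omega'}&&(\omega\sim\omega'),\label{R2}\\
x_{(r,1)}y_{(r,1)}\cdots x_{(r,l)}y_{(r,l)}&=1&&(r=t_1\cdots t_l\in\mathcal S).\label{R3}
\end{align}
Consider the four sets
\[
S_1=\Phi,\qquad S_2=\{y_\omega\},\qquad S_3=\{z_{\omega\omega'},z'_{\omega\omega'}\},\qquad S_4=\{x_\omega\}.
\]
The relations (\ref{R1})--(\ref{R3}) present $G_2$ on the generators $S_1\sqcup\dots\sqcup S_4$. Indeed, given (\ref{R1}), the relations (\ref{R2}) say that $u_\omega x_\omega w_\omega^{-1}$ depends only on the letter $t(\omega)$. If we name this element after that letter, (\ref{R3}) becomes $u_{(r,1)}^{-1}\,r\,u_{(r,1)}=1$.

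Put $J_1=\{1,2,3\}$, $J_2=\{3,4\}$, $J_3=\{2,4\}$, and $C_j=\la S_i:i\in J_j\ra$. The relations (\ref{R1}), (\ref{R2}) and (\ref{R3}) involve only the generators of $C_1$, $C_2$ and $C_3$, respectively.

By Lemma \ref{amalgam}, $(G_2,Y_1^*)$ extends $(G_1,Y_1)$. We claim that $C_j\subseteq Y_1^*$ for each $j$. Let $\theta\colon\Phi\to G_1$ be any map whose values are products of at most $4$ letters of $T$, and let $F^\theta=\la\theta(f)f:f\in\Phi\ra$. A freely reduced word in the elements $\theta(f)f$ expands to
\[
g_0f_1^{\pm1}g_1\cdots f_m^{\pm1}g_m,
\]
where $f_1^{\pm1}\cdots f_m^{\pm1}$ is freely reduced and each $g_i$ is a product of at most two elements $\theta(f)^{\pm1}$. Deleting the trivial inner $g_i$ gives a reduced form. Hence $F^\theta\subseteq Y_1^*$.

Now $C_1=F$. We have $C_2\le F^\theta$ for $\theta(u_\omega)=1$ and $\theta(w_\omega)=t(\omega)$. We have $C_3\le F^\theta$ for
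\[
\theta(u_{(r,i)})=t_1\cdots t_{i-1},\qquad\theta(w_{(r,i)})=t_1\cdots t_i ,
\]
where the equality $r=1$ in $G_1$ is used for $y_{(r,l)}$. This proves the claim.

\smallskip
\emph{Step 3: finite generation.} Embed each countable group $A_i=\la S_i\ra\le G_2$ in a $2$-generated group $B_i$. Let $\widehat G$ be obtained from $G_2$ by amalgamating $B_i$ over $A_i$ for $i=1,\dots,4$ in turn. Put $E_j=\la B_i:i\in J_j\ra$.

At the $i$-th stage we apply Corollary \ref{bounded} to $A_i$ and to the subgroups $\la C_j,B_{i'}:i'\in J_j,\ i'<i\ra$ for which $i\in J_j$. These subgroups contain $A_i$ and are bounded by induction. After four stages we obtain (b).

Eliminating the generators $S_i$ shows that $\widehat G$ is the quotient of $B_1*\dots*B_4$ by (\ref{R1})--(\ref{R3}). Each of these relations holds in one of the $E_j$. So $\widehat G$ is obtained from $E_1*E_2*E_3$ by identifying the two copies of each of $B_2$, $B_3$ and $B_4$. This takes six relations, which proves (a).

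Finally, if $\mathcal R$ is recursively enumerable, then the above presentations of $G_1$ and $G_2$ are recursive. The words in $S_i$ that are trivial in $G_2$ then form a recursive presentation of $A_i$. Choosing $B_i$ as in Section 2 gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
The subgroups $E_j$ in Proposition \ref{key} are finitely generated and recursively presented, so they embed in finitely presented groups $P_j$. Let $P$ be obtained from $\widehat G$ by amalgamating $P_j$ over $E_j$ for $j=1,2,3$. By (a), $P$ is the quotient of $P_1*P_2*P_3$ by finitely many relators. By (b) and Corollary \ref{bounded}, every pair $(G,Y)$ with $\Gamma(G,Y)$ hyperbolic has an extension $(P,Z)$.
\end{proof}

\section{Constructing effective sequences}

\begin{lem}\label{hyp}
There is an effective sequence such that every non-elementary hyperbolic group surjects onto one of its terms.
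\end{lem}

\begin{proof}
We run the following procedure in parallel on all finite presentations $G=\la X\mid\mathcal R\ra$ and all pairs of words $a,b$. Below, $c$ and $c'$ range over the two symbols $a,b$, and lengths refer to $X$.

Papasoglu's algorithm \cite{Pap} halts if and only if $G$ is hyperbolic. It provides a hyperbolicity constant $\delta$, and hence a solution of the word problem. Next, for each $c$, search for $k\ge1$ such that $g=c^k$ satisfies $|g^2|>|g|+\delta$. The search succeeds if $c$ has infinite order, since then $|c^k|/k$ has a positive limit. For such $g$, inequality (\ref{four}) applied to $1,g^{m-1},g^m,g^{m+1}$ gives $|g^m|<\max\{|g^{m-1}|,|g^{m+1}|\}$. So $|g^m|$ is strictly increasing for $m\ge0$, and subadditivity gives $|c^m|\ge|m|/k$. Thus $\la c\ra$ is a quasi-geodesic with known constants, and membership in it is decidable.

For $u\in G$, choose $\pi_c(u)\in\Z$ so that $c^{\pi_c(u)}$ is a nearest point of $\la c\ra$ to $u$. The Morse lemma and thinness of quadrilaterals give a computable $\kappa\in\N$ such that:
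\begin{enumerate}
\item[(i)] $|\pi_c(u)-\pi_c(v)|\le\kappa$ for adjacent $u,v$;
\item[(ii)] if $u,v\in g\la c'\ra$ and $\pi_c(u)+\kappa\le l\le\pi_c(v)-\kappa$, then $c^l$ is within distance $\kappa$ of $g\la c'\ra$.
\end{enumerate}
Let $M$ be the number of elements of length at most $\kappa$. Check the following decidable condition: if $|f|\le\kappa$, $1\le l\le M$ and $f^{-1}c^lf\in\la c'\ra$, then $c=c'$ and $f\in\la c\ra$. If it holds, output the presentation together with $(a,b,N)$, where $N\ge\max\{\delta,2\kappa+M\}$.

This triple is a certificate, with $Y=X^{\pm1}\cup\{1\}$. Indeed, suppose that $u,v\in g\la c'\ra$ and $\pi_c(v)-\pi_c(u)\ge2\kappa+M$. By (ii), for $M+1$ consecutive values of $l$ we have $c^lf_l\in g\la c'\ra$ with $|f_l|\le\kappa$. Two of the $f_l$ coincide, so the condition we checked gives $c=c'$ and $g\in\la c\ra$. Therefore each edge outside $\Gamma(\la c\ra,\la c\ra)$ changes $\pi_c$ by at most $N$, and $\hd(1,c^m)\ge|m|/N$.

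The outputs form an effective sequence. The quotient of a non-elementary hyperbolic group by its finite radical occurs in it. For by Lemma \ref{three} this quotient contains a hyperbolically embedded pair of infinite cyclic subgroups, and generators of such a pair pass the check.
\end{proof}

Our second sequence is designed to have small growth rates. We follow the method of Sauer and Schesler \cite{SS}, in which Grigorchuk's group acts on a finite level of the binary tree and the growth is controlled by a theorem of Bartholdi and Erschler.

Let $\mathcal G$ be the first Grigorchuk group, generated by its standard set $\Sigma$ of four involutions. It has subexponential growth \cite{Gri}. The Schreier graph of its action on $L=\{0,1\}^n$ is a path, with loops and multiple edges, joining $\rho=1^n$ to its sibling $\eta=1^{n-1}0$ (see \cite[Section 3]{SS}). By \cite[Section 4]{BE}, there are $C>0$ and $\alpha<1$ such that
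\begin{equation}\label{inverted}
\#\{s_1\cdots s_i(1^\infty):0\le i\le\ell\}\le C\ell^\alpha\qquad\text{for all }\ell\ge1,\ s_1,\dots,s_\ell\in\Sigma.
\end{equation}

Fix $n\ge2$ and put $S=(L\sqcup\{*\})\times L$. Let $\Pi\le Sym(S)$ be generated by the diagonal action of $\mathcal G$, which fixes $*$, and by the involution $\tau$ that exchanges $\rho$ and $*$ in the first coordinate. Then $\Pi$ contains all permutations of the first coordinate, so it is transitive on $S$. Let $\Delta$ be the graph on $S$ in which distinct vertices are adjacent if they agree in one coordinate. Let $W$ be the right-angled Coxeter group on $S$ in which distinct generators commute exactly when they are not adjacent in $\Delta$. We set $T_n=W\rtimes\Pi$. This group is generated by $\Sigma$, $\tau$ and $\sigma=(\eta,\eta)\in S$.

\begin{lem}\label{growth}
The growth rates of $T_n$ with respect to these generators tend to $1$.
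\end{lem}

\begin{proof}
Suppose that $2\ell<2^n-1$ and put $k=C\ell^\alpha$. In a word of length at most $\ell$, move all letters of $\Sigma$ to the right. We obtain a product of elements $g_i\tau g_i^{-1}$ and $g_i\sigma g_i^{-1}$, followed by an element of the $\ell$-ball $B_{\mathcal G}(\ell)$ of $\mathcal G$. Here the $g_i$ are prefixes of one word in $\Sigma$. By (\ref{inverted}) there are at most $k$ points $g_i\rho$. The same holds for the points $g_i\eta$, which are their siblings. These two sets lie within distance $\ell$ of opposite ends of the Schreier graph, so they are disjoint.

It follows that the generators $g_i\sigma g_i^{-1}=(g_i\eta,g_i\eta)$ commute with each other and with the transpositions $g_j\tau g_j^{-1}=(g_j\rho\ \,*)$. So our element is determined by an element of $B_{\mathcal G}(\ell)$, a subset of at most $k$ out of $\ell+1$ given points, and a permutation moving at most $k+1$ out of $\ell+2$ given points. Hence the $\ell$-ball of $T_n$ has at most $|B_{\mathcal G}(\ell)|\,(\ell+3)^{3k+2}$ elements. This bound is subexponential in $\ell$ and independent of $n$. By submultiplicativity, the growth rate of $T_n$ is at most its $\ell$-th root.
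\end{proof}

\begin{lem}\label{cox}
The sequence $(T_n)$ is effective.
\end{lem}

\begin{proof}
A finite presentation of $T_n$ on $S\cup\Pi$ is computable from $n$. The group acts on the Davis complex $\mathcal C$ of $W$, a CAT(0) cube complex with vertex set $W$, and $\Pi$ fixes the vertex $1$. Hyperplanes are labelled by elements of $S$, and crossing hyperplanes have distinct labels.

Let $Y$ be the set of $g\in T_n$ such that $1$ and $g\cdot1$ lie in the carrier of a common hyperplane. It contains $S\cup\Pi$. Sending $g$ to a hyperplane whose carrier contains $g\cdot1$ defines a quasi-isometry, with universal constants, from $\Gamma(T_n,Y)$ to the contact graph of $\mathcal C$. The vertices of the latter are hyperplanes, adjacent when their carriers meet. Contact graphs are uniformly quasi-isometric to trees \cite[Theorem 4.1]{Hag}. So $\Gamma(T_n,Y)$ is $\delta_0$-hyperbolic for some $\delta_0\in\N$ independent of $n$.

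Call a word $c=s_1\cdots s_p$ in $S$ \emph{admissible} if $p>|\Pi|$ is prime, $c$ spells a closed walk through all vertices of $\Delta$, and no element of $\Pi$ takes $c$ to a cyclic permutation of its reverse. The graph $\Delta$ is connected, non-bipartite and regular of some degree $d\ge2$. So for large $p$ the number of closed walks of length $p$ through all vertices is at least a fixed positive multiple of $d^p$. Only $O(pd^{p/2})$ of them violate the last condition. Hence an exhaustive search finds admissible words $a,b$ of different lengths. Let $M$ be the product of their lengths.

For $c\in\{a,b\}$, let $\ell_c$ be the line through $1$ labelled by $\cdots ccc\cdots$. Consecutive letters do not commute, so $\ell_c$ is convex and the hyperplanes crossing it are pairwise disjoint. Suppose that $g\ell_{c'}=\ell_c$, and let $\pi$ be the image of $g$ in $\Pi$. Comparing least periods gives $c=c'$. By admissibility $g$ preserves the direction of $\ell_c$, so $\pi(s_i)=s_{i+k}$ for some $k$ and all $i$ modulo $p$. Then $s_i=s_{i+k|\Pi|}$ for all $i$, which forces $p\mid k$ and $\pi=1$. Thus $g\in\la c\ra$.

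Consider an edge of $\Gamma(T_n,Y\sqcup\la a\ra\sqcup\la b\ra)$ outside $\Gamma(\la c\ra,\la c\ra)$, and let $u,v\in\mathcal C$ be the images of its endpoints. We claim that their nearest point projections to $\ell_c$ are at distance at most $M$. Otherwise more than $M$ consecutive hyperplanes of $\ell_c$ separate $u$ from $v$. All labels occur among them, so no hyperplane crosses them all.

If $u$ and $v$ lie in the carrier of $h$, then each of these hyperplanes equals or crosses $h$. Since they are pairwise disjoint, all of them cross $h$, a contradiction. Otherwise $u$ and $v$ lie on a line $g\ell_{c'}\ne\ell_c$, which is then crossed by all these hyperplanes. A hyperplane separating the two lines would cross them all, so the lines meet. By convexity they share a segment of length greater than $M$. The labels of both lines have period $M$, so the lines coincide, which is again a contradiction.

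Hence $\hd(1,c^m)\ge|m|/M$, and $(a,b,\max\{\delta_0,M\})$ is a certificate.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
(a)$\Rightarrow$(c). Divide the common quotient by its finite radical. The resulting finitely presented group has a certificate, and we take the constant sequence.

(c)$\Rightarrow$(b). We run the argument of \cite[Section 5]{MO} with computable choices. Let $G_k=\la X_k\mid\mathcal R_k\ra$ have certificates $(a_k,b_k,N_k)$, witnessed by sets $Y_k$. For $c\in\{a_k,b_k\}$ we have $|c^m|_{Y_k}\ge\hd(1,c^m)\ge|m|/N_k$, and $|c|_{Y_k}$ is at most the length of the word $c$. So the Morse lemma gives a computable integer $C_k\ge N_k$ such that $\la a_k\ra$ and $\la b_k\ra$ are $C_k$-quasiconvex in $\Gamma(G_k,Y_k)$. Let $Z_k$ be the ball of radius $C_k$ in this graph. With respect to $Z_k$ we have
\begin{equation}\label{lower}
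\hd(1,c^m)\ge|m|/(C_kN_k)\qquad(c\in\{a_k,b_k\}).
\end{equation}

Let $K=\la x_0\ra$ be infinite cyclic, and put $G=K*G_1*G_2*\cdots$ and $Z=\{x_0^{\pm1}\}\cup\bigcup_kZ_k$. By Lemma \ref{uniform},
\[
\{\la a_k\ra,\la b_k\ra\}_{k\in\N}\cup\{K\}\h(G,Z).
\]
A simple path between elements of $G_k$ stays in $G_k$, so (\ref{lower}) also holds in $G$. Fix $n$ and $r$ as in Proposition \ref{SC}. Enumerate all pairs $(z,k)$ with $z\in\{x_0\}\cup\bigcup_jX_j$ and $k\in\N$. For each pair impose one relator (\ref{W}), using as exponents the first $n$ unused integers greater than $rC_kN_k$.

The quotient $\overline G$ is acylindrically hyperbolic and has a recursive presentation. For each $k$ it is generated by the images of $a_k$ and $b_k$. So it is a common quotient of the $G_k$, and the words in $a_1,b_1$ that are trivial in $\overline G$ form a recursive presentation on two generators.

(b)$\Rightarrow$(a). Let $G$ be a quotient as in (b). We may assume that its finite radical is trivial. Take $Y$, $A=\la a\ra$, $B=\la b\ra$ and $K$ from Lemma \ref{three}. By Theorem \ref{embed}, $(G,Y)$ has an extension $(P,Z)$ with $P$ finitely presented. Let $U$ be a finitely presented group containing all finitely presented groups. By Lemma \ref{amalgam} we may replace $P$ by $P*U$ and assume that $U\subseteq Z$. We may also assume that $Z$ contains a finite generating set $X$ of $P$.

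We have $\{A,B,K\}\h(P,Z)$. Apply Proposition \ref{SC}, imposing one relator (\ref{W}) with sufficiently large exponents for each $z\in X$. The quotient $Q$ is finitely presented and acylindrically hyperbolic, and $U$ embeds in it. It is generated by the images of $a$ and $b$, so $G$ surjects onto it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
By \cite[Theorem 1.1]{MO}, the family has a finitely generated acylindrically hyperbolic common quotient $G$, and we may assume that its finite radical is trivial. Repeat the last argument with the group $\widehat G$ of Proposition \ref{key} in place of $P*U$, and with $E_1\cup E_2\cup E_3\subseteq Z$. We obtain an epimorphism $\gamma\colon\widehat G\to Q$, defined by finitely many relators, such that $Q$ is generated by two elements of $\gamma(G)$.

The groups $E_j$ embed in $Q$, and Proposition \ref{key}(a) gives the required presentation. Moreover, $\gamma(K)$ is proper, infinite, and hyperbolically embedded with respect to a set containing all the $\gamma(E_j)$. By \cite[Theorem 5.4 and Lemma 5.12]{Osi16}, this set can be enlarged to a set $Z''$ such that $\Gamma(Q,Z''\sqcup\gamma(K))$ is hyperbolic and the action of $Q$ on it is acylindrical and non-elementary. The subgroups $\gamma(E_j)$ have bounded orbits in this graph.
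\end{proof}

The next proof hides the running time of a Turing machine in the order of a finite intersection of edge groups. The diagonal subgroup used in it is borrowed from the proof of Higman's theorem.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $F$ be Abels' group over the ring $\mathbb F_2[s,s^{-1},(1+s)^{-1}]$, that is, the group of invertible upper triangular $4\times4$ matrices whose first and last diagonal entries are $1$. It is solvable, and it is finitely presented by \cite[Corollary 1.7]{CT}. The elementary matrices $z_j=e_{14}(s^j)$, $j\in\Z$, are linearly independent central involutions lying in $[F,F]$. Conjugation by ${\rm diag}(s,1,1,1)$ is an automorphism $\alpha$ of $F$ with $\alpha(z_j)=z_{j+1}$.

Enumerate the Turing machines. Put $\Delta_m=\la z_1,\dots,z_{2T}\ra$ if the $m$-th machine halts after exactly $T\ge1$ steps, and $\Delta_m=1$ if it never halts. The free product of the groups $F/\Delta_m$ has a recursive presentation. As recalled in Section 2, it embeds in a finitely presented group $H$ by a computable map. This gives computable homomorphisms $\beta_m\colon F\to H$ with kernels $\Delta_m$. In particular, $\beta_m(z_0)\ne1$. By \cite[Lemma 3.6]{Mil}, from a word $w\ne1$ in $H$ one can compute a finite presentation of a group which contains $H$ and is normally generated by $w$. Let $H_m$ be this group for $w=\beta_m(z_0)$. Define $V_m=F\times H_m$ and
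\[
G_m=\big\la V_m,\,t\ \big|\ t\,(f,\beta_m(f))\,t^{-1}=(\alpha(f),1),\ f\in F\big\ra .
\]
It suffices to let $f$ run over generators of $F$, so a finite presentation of $G_m$ is computable from $m$.

The two associated subgroups are proper in $V_m$ and are conjugate in $G_m$. Their intersection $\Delta_m\times1$ is finite. An HNN extension with these properties is acylindrically hyperbolic \cite[Corollary 2.3]{MO15}. Our sequence consists of the groups $G_m$ and the non-elementary hyperbolic group $Alt(5)*Alt(5)$.

Let $Q$ be a recursively presented common quotient. It is finitely generated and perfect. Put $L_{m,n}=\la t^iV_mt^{-i}:|i|\le n\ra$. The union of these subgroups over $n$ contains $[G_m,G_m]$. So every epimorphism $G_m\to Q$ maps some $L_{m,n}$ onto $Q$. Since $G_m$ is finitely presented and equality in $Q$ is recursively enumerable, an exhaustive search computes from $m$ a homomorphism $\phi_m\colon G_m\to Q$ and a number $n(m)$ such that $\phi_m(L_{m,n(m)})=Q$.

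The halting problem is undecidable, so for some $m$ the $m$-th machine halts after $T\ge n(m)$ steps. Fix this $m$ and identify $F$ with $F\times1$. In $G_m$ we have
\[
t\,(z_0,\beta_m(z_0))\,t^{-1}=z_1,\qquad tz_jt^{-1}=z_{j+1}\quad(1\le j\le2T).
\]
For $|i|\le T$, the element $z_{T+1}=t^iz_{T+1-i}t^{-i}$ centralizes $t^iV_mt^{-i}$. Hence its image is central in $Q$, and so is the image of its conjugate $(z_0,\beta_m(z_0))$. As $z_0$ commutes with $H_m$, the image of $\beta_m(z_0)$ is central in $\phi_m(H_m)$. But $\beta_m(z_0)$ normally generates $H_m$ and lies in $[H_m,H_m]$. Therefore $\phi_m(H_m)=1$. It follows that $Q$ is a quotient of the solvable group $F\rtimes_\alpha\Z$. Being perfect, $Q$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Interleaving the sequences of Lemmas \ref{hyp} and \ref{cox} gives an effective sequence. By Theorem \ref{main}, the non-elementary hyperbolic groups and the groups $T_n$ have a common finitely presented acylindrically hyperbolic quotient $Q$. By \cite[Lemma 5.2]{MO}, every common quotient of all non-elementary hyperbolic groups has properties (a)--(e).

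The group $Q$ has exponential growth, since it contains a non-abelian free subgroup. Growth rates do not increase under epimorphisms. So by Lemma \ref{growth} the images of the chosen generating sets of the groups $T_n$ are generating sets of $Q$ whose growth rates tend to $1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHO} C. Abbott, D. Hume, D. Osin, Extending group actions on metric spaces, \emph{J. Topol. Anal.} \textbf{12} (2020), 625--665.

\bibitem{Aetal} G. Arzhantseva, M. Bridson, T. Januszkiewicz, I. Leary, A. Minasyan, J. \'Swi\k{a}tkowski, Infinite groups with fixed point properties, \emph{Geom. Topol.} \textbf{13} (2009), 1229--1263.

\bibitem{BE} L. Bartholdi, A. Erschler, Growth of permutational extensions, \emph{Invent. Math.} \textbf{189} (2012), 431--455.

\bibitem{Bow} B. Bowditch, Uniform hyperbolicity of the curve graphs, \emph{Pacific J. Math.} \textbf{269} (2014), 269--280.

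\bibitem{CK} I. Chatterji, M. Kassabov, Examples of finitely presented groups with strong fixed point properties and property (T). \texttt{arXiv:2601.22907}

\bibitem{CT} Y. Cornulier, R. Tessera, Dehn function and asymptotic cones of Abels' group, \emph{J. Topol.} \textbf{6} (2013), 982--1008.

\bibitem{DGO} F. Dahmani, V. Guirardel, D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Memoirs AMS} \textbf{245} (2017), no. 1156.

\bibitem{Gri} R. Grigorchuk, Degrees of growth of finitely generated groups and the theory of invariant means, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{48} (1984), 939--985.

\bibitem{Hag} M. Hagen, Weak hyperbolicity of cube complexes and quasi-arboreal groups, \emph{J. Topol.} \textbf{7} (2014), 385--418.

\bibitem{Hig} G. Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} \textbf{262} (1961), 455--475.

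\bibitem{Hull} M. Hull, Small cancellation in acylindrically hyperbolic groups, \emph{Groups Geom. Dyn.} \textbf{10} (2016), 1077--1119.

\bibitem{LS} R. Lyndon, P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{Mil} C. F. Miller III, Decision problems for groups: survey and reflections, in \emph{Algorithms and classification in combinatorial group theory}, MSRI Publ. \textbf{23}, Springer, 1992, 1--59.

\bibitem{MO15} A. Minasyan, D. Osin, Acylindrical hyperbolicity of groups acting on trees, \emph{Math. Ann.} \textbf{362} (2015), 1055--1105.

\bibitem{MO} A. Minasyan, D. Osin, Acylindrically hyperbolic groups with exotic properties, \emph{J. Algebra} \textbf{522} (2019), 218--235. \texttt{arXiv:1804.08767}

\bibitem{Ols} A. Yu. Olshanskii, On subgroup distortion in finitely presented groups, \emph{Sb. Math.} \textbf{188} (1997), 1617--1664.

\bibitem{Osi16} D. Osin, Acylindrically hyperbolic groups, \emph{Trans. Amer. Math. Soc.} \textbf{368} (2016), 851--888.

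\bibitem{Pap} P. Papasoglu, An algorithm detecting hyperbolic groups, in \emph{Geometric and computational perspectives on infinite groups}, DIMACS Ser. \textbf{25}, Amer. Math. Soc., 1996, 193--200.

\bibitem{SS} R. Sauer, E. Schesler, Non-uniform exponential growth and the decay of growth rates in growing dimensions. \texttt{arXiv:2605.30163}

\bibitem{Wag} F. Wagner, Malnormal subgroups of finitely presented groups. \texttt{arXiv:2404.00841}

\end{thebibliography}
\end{document}
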